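\documentclass{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs}
\usepackage{chngcntr}
\usepackage[colorlinks=true]{hyperref}

\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{intro-theorem}{Theorem}
\expandafter\renewcommand\csname theintro-theorem\endcsname{\Alph{intro-theorem}}
\newtheorem{intro-corollary}[intro-theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\shO}{\mathscr{O}}
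\newcommand{\derR}{\mathbf{R}}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title{Ampleness for Hodge line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Griffiths line bundle is ample on the smooth quasi-projective base of any family of canonically polarized manifolds without odd cohomology whose moduli map is quasi-finite. No Torelli-type hypothesis is made.
\end{abstract}

\maketitle

\setlength{\parskip}{0.19\baselineskip}

\subsection{Introduction}

Let $U$ be a smooth quasi-projective complex variety. By a \emph{family} over $U$ we mean a smooth projective morphism $f\colon X\to U$ with connected fibers, whose dimension we denote by $n$. The Hodge bundles of the family combine into the \emph{Griffiths line bundle}
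\[
\Lambda:=\bigotimes_{p,q}\big(\det R^qf_*\Omega^p_{X/U}\big)^{\otimes p}.
\]
Griffiths \cite{Gri} showed that the Hodge metric on $\Lambda$ has semi-positive curvature, which degenerates exactly along the kernel of the differential of the period map. His computation is at the origin of the semi-positivity theorems of Fujita \cite{Fuj} and Kawamata \cite{Kaw}, and of those of Zuo \cite{Zuo}, Brunebarbe \cite{Bru} and Popa--Wu \cite{PW} for kernels of Kodaira--Spencer maps. When the period map is quasi-finite, $\Lambda$ is ample by a theorem of Bakker--Brunebarbe--Tsimerman \cite{BBT}.

For canonically polarized manifolds, however, the period map can have positive dimensional fibers in moduli \cite{Tod}, and can even be constant. For this reason the polarizations of moduli spaces in \cite{Vie} come from pluricanonical forms, and the hyperbolicity theorems of \cite{VZ} and \cite{PS} apply Hodge theory to auxiliary branched covers. Here we show that when the fibers have no odd cohomology, the Hodge bundles of the family itself provide an ample line bundle, whatever the period map is.

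\begin{intro-theorem}\label{thm:main}
Let $f\colon X\to U$ be a family of canonically polarized manifolds with quasi-finite moduli map. If the odd Betti numbers of the fibers are zero, then $\Lambda$ is ample on $U$.
\end{intro-theorem}

If the period map is not generically finite, the canonical extension of $\Lambda$ to a compactification is not big. The sections given by the theorem then have poles at infinity, so the statement is also a restriction on the boundary of $U$.

\begin{intro-corollary}\label{cor:affine}
Under the assumptions of Theorem \ref{thm:main}, the following hold:

\noindent
(1) Every connected closed algebraic subset of $U$ contracted by the period map is quasi-affine.

\noindent
(2) If $h^{p,q}(X_t)=0$ for $p\neq q$, then $U$ is quasi-affine.

\noindent
(3) If $U$ is not quasi-affine, then the monodromy group of $f$, and hence $\pi_1(U)$, contains a non-abelian free group.
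\end{intro-corollary}

Part (2) is an analogue in general type, and in all dimensions, of Borcherds' theorem \cite{Bor} that the moduli space of Enriques surfaces is quasi-affine. Pappas \cite{Pap} derived that theorem from Grothendieck--Riemann--Roch, and our proof begins in the same way. A formula of Bershadsky--Cecotti--Ooguri--Vafa \cite{BCOV} gives, in the absence of odd cohomology,
\[
12\,c_1(\Lambda)=f_*\big(c_1(\omega_{X/U})\cdot c_n(T_{X/U})\big).
\]
For Enriques surfaces $c_1(\omega_{X/U})$ comes from the base, and the right hand side can be read off at once. For surfaces of general type over a complete curve, it is bounded below by Miyaoka's inequality; see \cite{Ohn}. In higher dimension the top Chern class is not controlled by inequalities of this kind, and we obtain its positivity from the Hodge--Riemann relations. In the next two statements, \emph{semi-positive} refers to an analytic form of weak positivity over $U$, modulo boundary divisors; see Definition \ref{def:sp}.

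\begin{intro-theorem}\label{thm:transfer}
Let $f\colon X\to U$ be any family whose fibers have no odd cohomology, and let $H$ be an ample line bundle on $X$. Then $f_*\big(c_1(H)\cdot c_n(T_{X/U})\big)$ is semi-positive.
\end{intro-theorem}

For a projective bundle $\PP(E)$ and $H=\shO(1)$, this class is $c_1(\det E)$. In general it is the trace of the Lefschetz operator on $\derR f_*\QQ$. In Section \ref{transfer} we write this trace as a positive combination of classes of the following kind, attached to the family $X\times_UX\to U$.

\begin{intro-theorem}\label{thm:HR}
Let $g\colon Z\to U$ be a family whose fibers have dimension $m$ and no odd cohomology, and let $L$ be an ample line bundle on $Z$. Let $0\le 2k\le m$, and let $\alpha\in H^{2k}(Z,\QQ)$ restrict to an $L$-primitive Hodge class on each fiber. Then the class
\[
(-1)^k g_*\big(c_1(L)^{m-2k+1}\cdot\alpha^2\big)\in H^2(U,\QQ)
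\]
is semi-positive.
\end{intro-theorem}

When $U$ is a complete curve, this follows from the Hodge--Riemann relations on $Z$. The issue is to obtain positivity at every point of an open base of any dimension, with control at infinity. In Section \ref{primitive} we cut $Z$ by hypersurfaces until $\alpha$ vanishes on the fibers. This is the usual passage from Hodge classes to normal functions, and the role played in it by nodal sections is familiar from \cite{BFNP}. The class above then becomes a height in the sense of Beilinson \cite{Bei}. The semi-positivity of the corresponding curvature form is due to Hain \cite{Hai} and Pearlstein--Peters \cite{PP}, and its boundary behavior is studied by Brosnan--Pearlstein \cite{BP}. We need to know its exact cohomology class across the nodal fibers, so in Section \ref{normal_crossings} we construct it directly from $L^2$ harmonic forms.

Viehweg and Zuo \cite[Problem 1.5]{VZ} asked whether the logarithmic cotangent bundle of the base is weakly positive without a Torelli hypothesis, and Lu--Sun--Zuo \cite{LSZ} expect $\pi_1(U)$ to have exponential growth. We do not settle either question. For fibers without odd cohomology, Corollary \ref{cor:affine}(3) leaves the second open only when $U$ is quasi-affine. Our method also requires $U$ to be smooth, and we do not know whether Theorem \ref{thm:main} holds for canonically polarized manifolds with odd cohomology; see Remark \ref{rem:odd}.

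\subsection{Background material}\label{background}

This section contains the positivity notion used in the paper, together with the results on direct images and on $L^2$ cohomology that we quote. Cohomology is taken in the classical topology, and Tate twists are omitted. We often write $L$ for $c_1(L)$. By having \emph{no odd cohomology} we always mean that the odd Betti numbers vanish.

\noindent
{\bf Semi-positive classes on open varieties.}
We fix a smooth projective compactification $Y$ of $U$, and a very ample line bundle $A$ on $Y$.

\begin{definition}\label{def:sp}
A class $\xi\in H^2(U,\RR)$ is \emph{semi-positive} if for every $u\in U$ there is a closed positive $(1,1)$-current $T$ on $Y$, smooth in a neighborhood of $u$, such that $[T]|_U=\xi$.
\end{definition}

These classes form a convex cone, which contains the restrictions of the ample classes on $Y$.

\begin{lemma}\label{criterion}
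Let $L$ be an algebraic line bundle on $U$. If $L-\varepsilon A$ is semi-positive for some $\varepsilon>0$, then $L$ is ample.
\end{lemma}

\begin{proof}
Fix $u\in U$, a current $T$ for $L-\varepsilon A$ as in the definition, and an extension $\bar L$ of $L$ to $Y$. The kernel of $H^2(Y,\RR)\to H^2(U,\RR)$ is spanned by the divisorial components $S_i$ of $Y\smallsetminus U$, so
\[
[T]=\bar L-\varepsilon A+\sum b_iS_i,\qquad b_i\in\RR.
\]
By adding to $T$ positive multiples of the currents of integration along the $S_i$, we can make the $b_i$ integers. By changing $\bar L$, we can then make them zero. Thus $\bar L$ has a singular hermitian metric which is smooth near $u$, and whose curvature dominates a K\"ahler form.

For $a\gg0$, the induced metric on $\bar L^{a}\otimes A^{-1}\otimes\omega_Y^{-1}$ still has strictly positive curvature after we add to its weight a cut-off of $\dim Y\cdot\log|z-u|^2$. The point $u$ is then isolated in the zero locus of the multiplier ideal. By Nadel vanishing \cite[Chapter 5]{Dem}, $\bar L^{a}\otimes A^{-1}$ has a section which does not vanish at $u$. Multiplying its powers by sections of powers of $A$, we see that the non-vanishing loci of sections of powers of $L$ contain a basis of Zariski neighborhoods of $u$. Since $u$ is arbitrary, $L$ is ample.
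\end{proof}

\noindent
{\bf Pluricanonical direct images.}
The assumption on the moduli map enters only through the following result of Viehweg.

\begin{theorem}\label{viehweg}
If $f\colon X\to U$ is a family of canonically polarized manifolds with quasi-finite moduli map, then $\omega_{X/U}^{\nu}\otimes f^*A^{-1}$ is globally generated on $X$ for some $\nu>0$.
\end{theorem}

Indeed, for $\mu\gg0$ the vector bundle $f_*\omega^\mu_{X/U}$ is ample on $U$; see \cite[Theorems 1.11 and 6.22]{Vie} or \cite[Proposition 3.4]{VZ}. Hence $S^b(f_*\omega_{X/U}^\mu)\otimes A^{-1}$ is globally generated on $U$ for some $b$, and its pull-back surjects onto $\omega_{X/U}^{b\mu}\otimes f^*A^{-1}$.

\noindent
{\bf $L^2$ cohomology.}
Let $B$ be a smooth projective variety, $D\subset B$ a simple normal crossings divisor, and $j\colon B^\circ=B\smallsetminus D\hookrightarrow B$ the inclusion. Let $\V$ be a polarized variation of Hodge structure on $B^\circ$ with quasi-unipotent local monodromies, and let $\cV^{p,q}$ be its smooth Hodge components. We normalize $\IC(\V)$ so that it restricts to $\V$ in degree $0$. It agrees with the sheaf $j_*\V$ on $B\smallsetminus\Sing D$.

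Choose a complete K\"ahler metric $\omega_P$ of Poincar\'e type on $B^\circ$; it dominates a K\"ahler metric on $B$. Let $\cL^\bullet$ be the complex of sheaves on $B$ of $\V_\CC$-valued forms $\varphi$ on $B^\circ$ such that $\varphi$ and $d\varphi$ are locally square integrable on $B$, for $\omega_P$ and the Hodge metric. A form of type $(a,b)$ with values in $\cV^{p,q}$ is said to have \emph{total type} $(a+p,b+q)$.

\begin{theorem}[\cite{Zuc}, \cite{CKS}, \cite{KK}]\label{L2}
With the notation above:

\noindent
(1) $\cL^\bullet$ is a complex of fine sheaves, quasi-isomorphic to $\IC(\V_\CC)$.

\noindent
(2) Every class in $\IH^i(B,\V_\CC)$ has a unique harmonic $L^2$ representative. Its components of each total type are harmonic and closed, and this defines a Hodge structure on $\IH^i(B,\V)$.

\noindent
(3) Assume that $B$ is a curve, and that $\V=R^lw_*\QQ$ for a family $w\colon W^\circ\to B^\circ$. Then $\IH^1(B,\V)$ is a sub-Hodge structure of a mixed Hodge structure on $H^1(B^\circ,\V)$, for which the Leray map
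\[
\ker\big(H^{l+1}(W^\circ,\QQ)\to H^{l+1}(W_t,\QQ)\big)\longrightarrow H^1(B^\circ,\V)
\]
is a morphism of mixed Hodge structures \cite[\S\S13--15]{Zuc}.
\end{theorem}

We will also use the fact that a smooth closed $L^2$ one-form of pure total type is harmonic. Such a form is killed by both components of $d=D'+D''$, since they have different total types, and so it is coclosed by the K\"ahler identities of \cite[\S2]{Zuc}.

\subsection{Normal crossings case}\label{normal_crossings}

We begin with a Hodge class which vanishes on the fibers of a morphism whose discriminant has normal crossings. Let $B$, $D$ and $B^\circ$ be as above, and let $k\geq1$.

\begin{proposition}\label{current}
Let $w\colon W\to B$ be a morphism of smooth projective varieties. Assume that over $B^\circ$ it is a family whose fibers have dimension $2k-1$ and satisfy $H^{2k-3}(W_t,\QQ)=0$. Let $\alpha\in H^{2k}(W,\QQ)$ be a Hodge class, and let
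\[
B^\circ\subseteq B'\subseteq B\smallsetminus\Sing D
\]
be a Zariski open set such that $\dim W_t=2k-1$ and $\alpha|_{W_t}=0$ for all $t\in B'$. Then there is a closed positive $(1,1)$-current $T$ on $B$, smooth on $B^\circ$, such that
\[
[T]=(-1)^kw_*(\alpha^2)\quad\text{in }H^2(B',\RR).
\]
\end{proposition}

\begin{proof}
Let $\V=R^{2k-1}w_*\QQ|_{B^\circ}$, with the skew-symmetric form $Q(x,y)=\int_{W_t}x\cdot y$. By assumption the whole of $\V$ is primitive. The Hodge--Riemann relations therefore say that
\begin{equation}\label{HRfiber}
\langle x,y\rangle:=(-1)^k\sqrt{-1}\,Q(x,\bar y)
\end{equation}
is a positive definite hermitian form on $\cV^{k-1,k}$.

\noindent
\emph{Step 1. A harmonic form.}
Since $\alpha$ vanishes on the fibers over $B'$, its restriction to $w^{-1}(B')$ comes from $H^{2k}(B',\tau_{\le 2k-1}\derR w_*\QQ)$. Through the map $R^{2k-1}w_*\QQ\to j_*\V$, it determines a class
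\[
a\in H^1(B',j_*\V)\subseteq H^1(B^\circ,\V).
\]
By the decomposition theorem \cite{BBD}, there is a projection $\derR w_*\QQ\to\IC(\V)[1-2k]$ which over $B^\circ$ induces the identity on $\V$. The image of $\alpha$ in $\IH^1(B,\V)$ agrees with $a$ on $B^\circ$, hence also on $B'$. Let $\varphi$ be its harmonic representative. It is a real closed $L^2$ one-form with values in $\V$.

\noindent
\emph{Step 2. The form $\varphi$ has total type $(k,k)$.}
Write $\varphi=\sum\varphi^{p,q}$, with $p+q=2k$. Embed $B$ in a projective space, with Fubini--Study form $\omega$, and put $d=\dim B$. For each component $\psi=\varphi^{p,q}$, let $\sigma_\psi$ be the semi-positive $(1,1)$-form whose restriction to any curve $C$ is $|\psi|_C|^2\,d\mathrm{vol}_C$. This expression does not depend on the metric on $C$. The integral of $\sigma_\psi\wedge\omega_P^{d-1}$ is a constant times $\|\psi\|^2$, so
\[
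\int_{B^\circ}\sigma_\psi\wedge\omega^{d-1}<\infty.
\]
By the Crofton formula, for almost every linear curve section $C\subseteq B$ all the forms $\varphi^{p,q}|_C$ are square integrable. We may take $C$ smooth and transverse to $D$.

The forms $\varphi^{p,q}|_C$ are closed and of pure total type, hence harmonic. They represent the Hodge components of $a|_C$, which has type $(k,k)$ by Theorem \ref{L2}(3). It follows that $\varphi^{p,q}|_C=0$ for $(p,q)\neq(k,k)$. The tangent lines to these curves are dense in the projectivized tangent bundle of $B^\circ$, so $\varphi=\varphi^{k,k}$.

\noindent
\emph{Step 3. A positive current.}
By Step 2, in local coordinates on $B^\circ$ we have $\varphi=\varphi'+\overline{\varphi'}$, where $\varphi'=\sum dt_i\otimes x_i$ and the $x_i$ are sections of $\cV^{k-1,k}$. This bundle is isotropic for $Q$, so \eqref{HRfiber} gives
\[
\beta:=(-1)^{k+1}Q(\varphi\wedge\varphi)=2\sqrt{-1}\sum_{i,l}\langle x_i,x_l\rangle\,dt_i\wedge d\bar t_l\ \geq\ 0.
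\]

The form $Q$ is bounded in the Hodge metric, and smooth forms on $B$ are bounded for $\omega_P$. Hence for local sections $\psi_1,\psi_2$ of $\cL^\bullet$, integration of $Q(\psi_1\wedge\psi_2)$ over $B^\circ$ defines a current on the corresponding open subset of $B$. As $\omega_P$ is complete, $B^\circ$ has an exhausting sequence of cut-off functions whose differentials tend uniformly to $0$. Stokes' theorem then shows that these currents satisfy the Leibniz rule. We obtain a morphism of complexes
\begin{equation}\label{pairing}
\cL^\bullet\otimes\cL^\bullet\longrightarrow\mathcal{C}_B^\bullet,
\end{equation}
where $\mathcal{C}_B^\bullet$ is the complex of currents on $B$. In particular $\beta$ defines a closed positive $(1,1)$-current $T$ on $B$, which is smooth on $B^\circ$.

\noindent
\emph{Step 4. The class of $T$.}
On $B'$, the complex $\cL^\bullet$ is a fine resolution of $j_*\V_\CC$, and \eqref{pairing} induces in degree $0$ the pairing
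\[
Q\colon j_*\V_\CC\otimes j_*\V_\CC\longrightarrow j_*\CC=\CC.
\]
It therefore computes the associated cup product, and $[T]|_{B'}=(-1)^{k+1}Q(a\cup a)$.

On the other hand, over $B'$ the class $w_*(\alpha^2)$ is computed by cup product followed by the Gysin morphism,
\[
\tau_{\le 2k-1}\derR w_*\QQ\otimes\tau_{\le 2k-1}\derR w_*\QQ\longrightarrow\derR w_*\QQ\longrightarrow\QQ[2-4k].
\]
The source lies in degrees $\le 4k-2$, so this morphism is determined by the induced map of sheaves $R^{2k-1}w_*\QQ\otimes R^{2k-1}w_*\QQ\to\QQ$. Since $\QQ=j_*\QQ$, that map is in turn determined by its restriction to $B^\circ$, which is $Q$. Thus
\[
w_*(\alpha^2)|_{B'}=-Q(a\cup a).
\]
The sign comes from moving a class of degree $1$ on the base past a class of degree $2k-1$ on the fiber. Comparing the two formulas completes the proof.
\end{proof}

\subsection{Primitive Hodge classes}\label{primitive}

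In this section we deduce Theorem \ref{thm:HR} from Proposition \ref{current}. We keep the notation and the assumptions of the theorem, and set
\[
r=m-2k+1.
\]

\noindent
{\bf Choice of the class.}
We first check that only the restriction of $\alpha$ to the fibers matters.

\begin{lemma}\label{lift}
If $\alpha'\in H^{2k}(Z,\QQ)$ agrees with $\alpha$ on the fibers, then $g_*(L^r\alpha'^2)=g_*(L^r\alpha^2)$.
\end{lemma}

\begin{proof}
Let $N^\bullet$ be the Leray filtration on $H^*(Z,\QQ)$. As $R^ig_*\QQ=0$ for $i$ odd, a class of even degree which vanishes on the fibers lies in $N^2$. This applies to $\alpha'-\alpha$, and by primitivity to $L^r(\alpha'+\alpha)$. Their product lies in $N^4H^{2m+2}(Z,\QQ)$, while $g_*$ already vanishes on $N^3H^{2m+2}(Z,\QQ)$.
\end{proof}

After replacing $L$ by a power, we can choose a finite dimensional subspace $V_0\subseteq H^0(Z,L)$ which embeds $Z$ in $\PP(V_0)$. Let $\bar Z$ be a smooth projective compactification of $Z$ with morphisms to $Y$ and to $\PP(V_0)$. By the global invariant cycle theorem \cite[4.1.1]{Del71}, the map
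\[
H^{2k}(\bar Z,\QQ)\longrightarrow H^0(U,R^{2k}g_*\QQ)
\]
is a surjection of polarizable Hodge structures, so it is surjective on Hodge classes. By Lemma \ref{lift}, we may assume from now on that $\alpha$ is the restriction of a Hodge class on $\bar Z$.

\noindent
{\bf Complete intersections.}
For $e\geq2$, let $V\subseteq H^0(Z,L^{e})$ be the image of $S^eV_0$. For $s=(s_1,\dots,s_r)\in V^r$ and $t\in U$, let $W_{s,t}\subseteq Z_t$ be the zero scheme of $s$. When $k\geq 1$, we call $(s,t)$ \emph{good} if
\[
\dim W_{s,t}=2k-1\quad\text{and}\quad\alpha|_{W_{s,t}}=0.
\]

\begin{lemma}\label{good}
Assume $k\geq1$. If $W_{s,t}$ is smooth of dimension $2k-1$, then $(s,t)$ is good. If $e\gg0$, then the pairs which are not good form a constructible subset of $V^r\times U$ of codimension at least $2$.
\end{lemma}

\begin{proof}
Let $F=W_{s,t}$ be smooth of dimension $2k-1$. By the Lefschetz hyperplane theorem, $H^{2k-2}(Z_t,\QQ)\to H^{2k-2}(F,\QQ)$ is an isomorphism. So is its dual, the Gysin map $H^{2k}(F,\QQ)\to H^{2k+2r}(Z_t,\QQ)$. This map sends $\alpha|_F$ to $e^rL^r\alpha|_{Z_t}=0$, which proves the first statement.

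The same theorem shows that $F$ has no odd cohomology outside of degree $2k-1$. Its Euler characteristic
\[
\chi(F)=\int_{Z_t}c(T_{Z_t})\cdot\Big(\frac{eL}{1+eL}\Big)^r
\]
is a polynomial in $e$, independent of $t$, with leading term $-\binom{m-1}{2k-1}(L^m\cdot Z_t)\,e^m$. Hence $H_{2k-1}(F,\QQ)\neq0$ for $e\gg0$. We fix such an $e$.

The good pairs form a constructible set, because $\alpha$ defines a section of the constructible sheaf on $V^r\times U$ with stalks $H^{2k}(W_{s,t},\QQ)$. It is enough to bound the codimension for each fixed $t$. Let $\Delta\subset V^r$ be the proper closed subset where $W_{s,t}$ is not smooth of dimension $2k-1$. It is the image of
\[
\{(z,s)\in Z_t\times V^r \mid s(z)=0 \text{ and } ds_1\wedge\cdots\wedge ds_r=0 \text{ on } T_zZ_t\}.
\]
Since $V$ separates $1$-jets, this set is a fiber bundle over $Z_t$ with irreducible fibers. Thus $\Delta$ is irreducible, and we only need to show that good points are dense in $\Delta$.

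On a dense open subset of $\Delta$, the sections $s_1,\dots,s_{r-1}$ cut out a smooth connected subvariety $Z'\subseteq Z_t$ of dimension $2k$. Fix these sections, and let $s_r$ be general among the sections whose zero locus $F_0\subset Z'$ is singular. As $e\geq2$, the hypersurface $F_0$ has a single ordinary double point and belongs to a Lefschetz pencil. Let $F$ be a nearby smooth member.

The vanishing cycles of the pencil are conjugate up to sign, and they span the kernel of $H_{2k-1}(F,\QQ)\to H_{2k-1}(Z',\QQ)$; see \cite[Chapters 2 and 3]{Voi}. The source is non-zero by the choice of $e$, and the target is $H_{2k-1}(Z_t,\QQ)=0$. So the vanishing cycle $\delta$ of $F_0$ is non-zero. In the exact sequence
\[
H^{2k-1}(F,\QQ)\xrightarrow{\ \int_\delta\ }\QQ\longrightarrow H^{2k}(F_0,\QQ)\longrightarrow H^{2k}(F,\QQ),
\]
the last map is therefore injective. It sends $\alpha|_{F_0}$ to $\alpha|_F=0$, so $(s,t)$ is good.
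\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HR}]
Fix $u\in U$ and $e\gg0$, and let $s\in V^r$ be general. By Bertini's theorem, $s$ cuts out a smooth subvariety $\bar W\subset\bar Z$ of codimension $r$, which is transverse to $Z_u$. Let $W=\bar W\cap Z$, with projection $w\colon W\to U$. Then
\begin{equation}\label{cut}
w_*(\alpha^2)=e^r\,g_*(L^r\alpha^2).
\end{equation}

If $k=0$, then $\alpha$ is a constant and $W$ does not meet $Z_u$. The closure in $Y$ of the effective divisor $w_*W$ misses $u$, and a multiple of its current of integration has the required properties.

Assume $k\geq1$. The set $U^\circ\subseteq U$ over which the fibers of $w$ are smooth of dimension $2k-1$ is Zariski open and contains $u$. These fibers are connected and satisfy $H^{2k-3}(W_t,\QQ)=0$. Choose a birational morphism $\mu\colon B\to Y$, with $B$ smooth and projective, which is an isomorphism over $U^\circ$ and such that $D=B\smallsetminus U^\circ$ is a simple normal crossings divisor. Resolve the rational map from the closure of $W$ to $B$ by blowing up only over the locus where $\mu^{-1}$ is not defined. The pull-back of $\alpha$ to the resulting smooth projective variety is a Hodge class.

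Since $s$ is general, Lemma \ref{good} shows that $(s,t)$ is good for all $t$ outside of a closed subset of $U\smallsetminus U^\circ$ which has codimension at least $2$ in $U$. Remove from $U$ this subset, the indeterminacy locus of $\mu^{-1}$, and $\mu(\Sing D)$. We are left with an open set $U'\supseteq U^\circ$, whose complement in $U$ has codimension at least $2$.

Proposition \ref{current} applies with $B^\circ=U^\circ$ and $B'=U'$, and gives a current $T$ on $B$. Its push-forward $\mu_*T$ is closed and positive on $Y$, is smooth near $u$, and has class $(-1)^kw_*(\alpha^2)$ on $U'$. The restriction $H^2(U,\RR)\to H^2(U',\RR)$ is injective, so the same equality holds on $U$. We conclude by \eqref{cut}.
\end{proof}

\subsection{The trace of the Lefschetz operator}\label{transfer}

We now prove Theorem \ref{thm:transfer}. Let $f\colon X\to U$ be a family whose fibers have no odd cohomology, and let $H$ be ample on $X$. We set
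\[
\tau(H):=f_*\big(H\cdot c_n(T_{X/U})\big)\in H^2(U,\QQ).
\]
This is the Becker--Gottlieb transfer \cite{BG} of $H$.

Let $g\colon Z=X\times_UX\to U$ be the fiber square, and let $H_1,H_2$ be the two pull-backs of $H$. The fibers of $g$ have dimension $2n$ and no odd cohomology, and $L=H_1\otimes H_2$ is ample on $Z$.

For even $k$ with $0\le k\le n$, let $P_k\subseteq R^kf_*\QQ$ be the local system of $H$-primitive classes. It carries the non-degenerate symmetric form $\int_{X_t}H^{n-k}xy$. The inverse of this form is a section
\[
\gamma_k\in H^0(U,P_k\otimes P_k)\subseteq H^0(U,R^{2k}g_*\QQ).
\]
It is a Hodge class on each fiber, since the form is a morphism of Hodge structures. It is also $L$-primitive, since every monomial in $(H_1+H_2)^{2n-2k+1}$ is divisible by $H_1^{n-k+1}$ or by $H_2^{n-k+1}$.

\begin{proposition}\label{formula}
There are classes $\alpha_k\in H^{2k}(Z,\QQ)$, restricting to $\gamma_k$ on the fibers, such that
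\[
\tau(H)=\frac12\sum_{\substack{0\le k\le n\\ k\ \mathrm{even}}}\binom{2n-2k+1}{n-k}^{-1}g_*\big(L^{2n-2k+1}\alpha_k^2\big).
\]
\end{proposition}

\begin{proof}
We work in the derived category of sheaves of $\QQ$-vector spaces on $U$. All shifts below are even, so no signs occur. We will repeatedly use that for local systems $P$ and $P'$, every morphism $P\to P'[e]$ with $e<0$ is zero.

Let $\cR=\derR f_*\QQ$, so that $\derR g_*\QQ=\cR\otimes\cR$, and let $\eta\colon\cR\to\cR[2]$ be cup product with $H$. Poincar\'e duality identifies the dual of $\cR$ with $\cR[2n]$. The evaluation
\[
\mathrm{ev}\colon\cR\otimes\cR\longrightarrow\QQ[-2n]
\]
is cup product followed by integration along the fibers. The coevaluation $\QQ\to\cR\otimes\cR[2n]$ is the class of the diagonal $X\subset Z$, as this acts as the identity correspondence. The normal bundle of the diagonal is $T_{X/U}$, so the self-intersection formula gives
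\begin{equation}\label{trace1}
\tr\eta:=\mathrm{ev}\circ(\eta\otimes1)\circ\mathrm{coev}=\tau(H).
\end{equation}

By \cite{Del68}, $\cR$ is the direct sum of its shifted cohomology sheaves. We can therefore choose morphisms $\iota_k\colon P_k[-k]\to\cR$ inducing the inclusions $P_k\subseteq R^kf_*\QQ$. By Hard Lefschetz, the morphisms $\eta^i\iota_k$ define an isomorphism
\begin{equation}\label{splitting}
\bigoplus_k\bigoplus_{i=0}^{n-k}P_k[-k-2i]\xrightarrow{\ \simeq\ }\cR.
\end{equation}
We index the summands by the pairs $(k,i)$. The trace of $\eta$ is the sum of the traces of its diagonal entries with respect to \eqref{splitting}. For $i<n-k$, the morphism $\eta$ sends the summand $(k,i)$ identically to the summand $(k,i+1)$, so the diagonal entry is zero. Denoting by $\theta_k\colon P_k\to P_k[2]$ the diagonal entry at $(k,n-k)$, we obtain
\begin{equation}\label{trace2}
\tr\eta=\sum_k\tr\theta_k.
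\end{equation}

Fix $k$ and put $j=n-k$. For $a\geq0$ consider
\[
Q_a:=\mathrm{ev}\circ(\eta^a\iota_k\otimes\iota_k)\colon P_k\otimes P_k\longrightarrow\QQ[2(a-j)].
\]
Then $Q_a=0$ for $a<j$, and $Q_j$ is the form whose inverse is $\gamma_k$. We claim that
\begin{equation}\label{claim}
Q_{j+1}=Q_j\circ(\theta_k\otimes1).
\end{equation}
To see this, expand $\eta^{j+1}\iota_k$ according to \eqref{splitting}. Its component in the summand $(l,i)$ is a morphism
\[
P_k\longrightarrow P_l[e],\qquad e=2n-k+2-l-2i.
\]
The pairing of that summand with $\iota_k$ is a morphism $P_l\otimes P_k\to\QQ[2-e]$. Since $e$ is even, only $e=0$ and $e=2$ can contribute to $Q_{j+1}$. The components with $e=0$ make up the map induced by $H^{j+1}$ on the cohomology of the fibers, which is zero on $P_k$. When $e=2$, the pairing is the Poincar\'e pairing between $H^iP_l$ and $P_k$ on the fibers. By the orthogonality of the Lefschetz decomposition, it vanishes unless $(l,i)=(k,j)$. This proves \eqref{claim}.

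Now set $\alpha_k=(\iota_k\otimes\iota_k)(\gamma_k)\in H^{2k}(Z,\QQ)$. Cup product and integration on $\cR\otimes\cR$ are the tensor products of those on the two factors, so
\[
g_*\big(H_1^aH_2^b\,\alpha_k^2\big)=(Q_a\otimes Q_b)(\gamma_k\otimes\gamma_k).
\]
Here $Q_a$ is applied to the first factors of the two copies of $\gamma_k$, and $Q_b$ to the second factors. If $a+b=2j+1$, the right hand side is zero unless $\{a,b\}=\{j,j+1\}$. Contracting $\gamma_k\otimes\gamma_k$ by $Q_j$ gives back $\gamma_k$, so by \eqref{claim} each of the two remaining terms equals
\[
Q_{j+1}(\gamma_k)=Q_j\circ(\theta_k\otimes1)(\gamma_k)=\tr\theta_k.
\]
Therefore $g_*(L^{2j+1}\alpha_k^2)=2\binom{2j+1}{j}\tr\theta_k$. Together with \eqref{trace1} and \eqref{trace2}, this is the desired formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Apply Theorem \ref{thm:HR} to $g$, $L$ and $\alpha_k$, with $m=2n$. As $k$ is even, every term of the sum in Proposition \ref{formula} is semi-positive.\footnote{The classes $\gamma_k$ are not known to be algebraic in general. This is why Theorem \ref{thm:HR} is stated for Hodge classes.}
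\end{proof}

\subsection{The Griffiths line bundle}\label{general}

In view of Theorem \ref{viehweg}, Theorem \ref{thm:main} is a special case of the following statement, in which the fibers need not be of general type.

\begin{theorem}\label{thm:general}
Let $f\colon X\to U$ be a family whose fibers have no odd cohomology. If $\omega_{X/U}^\nu\otimes f^*A^{-1}$ is globally generated on $X$ for some $\nu>0$, then $\Lambda$ is ample on $U$.
\end{theorem}

\begin{proof}
We first recall the computation in \cite{BCOV}. Let $x_1,\dots,x_n$ be the Chern roots of $T_{X/U}$, and $c_i$ its Chern classes. Differentiating
\[
\sum_p(-y)^p\ch(\Omega^p_{X/U})\td(T_{X/U})=\prod_i\frac{(1-ye^{-x_i})\,x_i}{1-e^{-x_i}}
\]
at $y=1$ gives
\begin{align*}
\sum_p(-1)^pp\,\ch(\Omega^p_{X/U})\td(T_{X/U})
&=-\sum_i\frac{x_i}{e^{x_i}-1}\prod_{l\neq i}x_l\\
&=-c_{n-1}+\frac n2c_n-\frac1{12}c_1c_n+\cdots.
\end{align*}
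By Grothendieck--Riemann--Roch, it follows that
\[
\sum_{p,q}(-1)^{p+q}\,p\cdot c_1\big(R^qf_*\Omega^p_{X/U}\big)=\frac1{12}\,\tau(\omega_{X/U}),
\]
where $\tau$ is extended linearly to all classes of degree $2$. Only terms with $p+q$ even occur, so the left hand side is $c_1(\Lambda)$. We also have $\tau(f^*A)=\chi A$, where $\chi$ is the Euler characteristic of the fibers, which is positive.

Let $H$ be ample on $X$. For every rational $\varepsilon>0$, the $\QQ$-line bundle $\nu\,\omega_{X/U}-f^*A+\varepsilon H$ is ample on $X$. By Theorem \ref{thm:transfer}, the class
\[
12\nu\,\Lambda-\chi A+\varepsilon\,\tau(H)
\]
is semi-positive. Now $\tau(H)$ is the class of a divisor on $U$, so it extends to a divisor class on $Y$. For small $\varepsilon$, the class $\frac\chi2A-\varepsilon\,\tau(H)$ is thus the restriction of an ample class. Adding the two, we find that $12\nu\,\Lambda-\frac\chi2A$ is semi-positive, and $\Lambda$ is ample by Lemma \ref{criterion}.
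\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:affine}]
Let $S\subseteq U$ be as in (1), with its reduced structure. The Hodge filtration is locally constant along $S$. The monodromy along $S$ preserves this filtration, a polarization and a lattice, so it is finite. It becomes trivial on a finite \'etale cover $S'\to S$.

The flat sections of the de Rham bundles on $S'$ are algebraic. Indeed, they are algebraic on a resolution of $S'$ by the regularity of the Gauss--Manin connection, and a section which is both rational and holomorphic is regular. They span the steps of the Hodge filtration, so $\Lambda$ is algebraically trivial on $S'$. Taking norms, we see that a power of $\Lambda|_S$ is trivial. By Theorem \ref{thm:main}, $\shO_S$ is ample, which means that $S$ is quasi-affine. This proves (1), and (2) is the case $S=U$.

For (3), suppose that the monodromy group contains no non-abelian free group. By the Tits alternative it is virtually solvable. The identity component of its Zariski closure is semisimple \cite[4.2.9]{Del71}, so the group is finite. By the theorem of the fixed part the period map is constant, and (1) shows that $U$ is quasi-affine.
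\end{proof}

\begin{remark}
Let $\mathscr{M}$ be a smooth locally closed substack of finite type of the moduli stack of canonically polarized manifolds without odd cohomology. Its coarse space $M$ is normal and quasi-projective, and $\mathscr{M}$ has a finite flat cover by a smooth quasi-projective variety \cite{KV}. Applying Theorem \ref{thm:main} to this cover and taking norms, we see that the $\QQ$-line bundle $\Lambda$ is ample on $M$.
\end{remark}

\begin{remark}\label{rem:odd}
The assumption on odd cohomology cannot be dropped from Theorem \ref{thm:general}. Kodaira's construction gives a non-isotrivial family $\Gamma\to U$ of curves of genus at least $2$, over a projective curve $U$, with an involution whose fiberwise quotient is a fixed curve $C$. Let $\mathbb{Z}/2$ act on an elliptic curve $E$ by a non-trivial translation, and set $X=(\Gamma\times E)/(\mathbb{Z}/2)$. Since $\omega_{\Gamma/U}$ is ample, the global generation hypothesis holds for $X\to U$. However $H^*(X_t,\QQ)\simeq H^*(C\times E,\QQ)$ is a constant variation of Hodge structure, so $\deg\Lambda=0$.
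\end{remark}

\begin{thebibliography}{BCOV}

\bibitem[BBT]{BBT} B. Bakker, Y. Brunebarbe and J. Tsimerman, \emph{o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. \textbf{232} (2023), 163--228.

\bibitem[BG]{BG} J. C. Becker and D. H. Gottlieb, \emph{The transfer map and fiber bundles}, Topology \textbf{14} (1975), 1--12.

\bibitem[Bei]{Bei} A. Beilinson, \emph{Height pairing between algebraic cycles}, in: $K$-theory, arithmetic and geometry, Lecture Notes in Math. 1289, Springer, 1987, 1--25.

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BCOV]{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri and C. Vafa, \emph{Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. \textbf{165} (1994), 311--427.

\bibitem[Bor]{Bor} R. Borcherds, \emph{The moduli space of Enriques surfaces and the fake monster Lie superalgebra}, Topology \textbf{35} (1996), 699--710.

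\bibitem[BFNP]{BFNP} P. Brosnan, H. Fang, Z. Nie and G. Pearlstein, \emph{Singularities of admissible normal functions}, Invent. Math. \textbf{177} (2009), 599--629.

\bibitem[BP]{BP} P. Brosnan and G. Pearlstein, \emph{Jumps in the Archimedean height}, Duke Math. J. \textbf{168} (2019), 1737--1842.

\bibitem[Bru]{Bru} Y. Brunebarbe, \emph{Symmetric differentials and variations of Hodge structures}, J. Reine Angew. Math. \textbf{743} (2018), 133--161.

\bibitem[CKS]{CKS} E. Cattani, A. Kaplan and W. Schmid, \emph{$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure}, Invent. Math. \textbf{87} (1987), 217--252.

\bibitem[Del68]{Del68} P. Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES \textbf{35} (1968), 107--126.

\bibitem[Del71]{Del71} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

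\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.

\bibitem[Fuj]{Fuj} T. Fujita, \emph{On K\"ahler fiber spaces over curves}, J. Math. Soc. Japan \textbf{30} (1978), 779--794.

\bibitem[Gri]{Gri} P. Griffiths, \emph{Periods of integrals on algebraic manifolds III}, Publ. Math. IH\'ES \textbf{38} (1970), 125--180.

\bibitem[Hai]{Hai} R. Hain, \emph{Normal functions and the geometry of moduli spaces of curves}, in: Handbook of moduli, Vol. I, International Press, 2013, 527--578.

\bibitem[KK]{KK} M. Kashiwara and T. Kawai, \emph{The Poincar\'e lemma for variations of polarized Hodge structure}, Publ. Res. Inst. Math. Sci. \textbf{23} (1987), 345--407.

\bibitem[Kaw]{Kaw} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. \textbf{43} (1981), 253--276.

\bibitem[KV]{KV} A. Kresch and A. Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. \textbf{36} (2004), 188--192.

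\bibitem[LSZ]{LSZ} X. Lu, R. Sun and K. Zuo, \emph{Topological hyperbolicity of moduli spaces of elliptic surfaces}, arXiv:2103.12490.

\bibitem[Ohn]{Ohn} K. Ohno, \emph{Some inequalities for minimal fibrations of surfaces of general type over curves}, J. Math. Soc. Japan \textbf{44} (1992), 643--666.

\bibitem[Pap]{Pap} G. Pappas, \emph{Grothendieck--Riemann--Roch and the moduli of Enriques surfaces}, Math. Res. Lett. \textbf{15} (2008), 117--120.

\bibitem[PP]{PP} G. Pearlstein and C. Peters, \emph{Differential geometry of the mixed Hodge metric}, Comm. Anal. Geom. \textbf{27} (2019), 671--742.

\bibitem[PS]{PS} M. Popa and C. Schnell, \emph{Viehweg's hyperbolicity conjecture for families with maximal variation}, Invent. Math. \textbf{208} (2017), 677--713.

\bibitem[PW]{PW} M. Popa and L. Wu, \emph{Weak positivity for Hodge modules}, Math. Res. Lett. \textbf{23} (2016), 1139--1155.

\bibitem[Tod]{Tod} A. Todorov, \emph{Surfaces of general type with $p_g=1$ and $(K,K)=1$. I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13} (1980), 1--21.

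\bibitem[Vie]{Vie} E. Viehweg, \emph{Quasi-projective moduli for polarized manifolds}, Ergeb. Math. Grenzgeb. (3) 30, Springer, 1995.

\bibitem[VZ]{VZ} E. Viehweg and K. Zuo, \emph{Base spaces of non-isotrivial families of smooth minimal models}, in: Complex geometry (G\"ottingen, 2000), Springer, 2002, 279--328.

\bibitem[Voi]{Voi} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\bibitem[Zuc]{Zuc} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. \textbf{109} (1979), 415--476.

\bibitem[Zuo]{Zuo} K. Zuo, \emph{On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications}, Asian J. Math. \textbf{4} (2000), 279--301.

\end{thebibliography}

\end{document}
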